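\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{algorithm}
\usepackage{natbib}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{\mathrm{TV}}
\renewcommand{\hat}{\widehat}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}[section]

\title{Choosing the scale by entropy: minimax and adaptive rates for linear regression with arbitrary noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
From $n$ observations of a linear model with $d$ Gaussian covariates, the coefficients can be estimated with error of order $\sqrt{d/n}$ if the noise is Gaussian and of order $d/n$ if it is uniform. Both rates are given by the Hellinger modulus of the noise, the usual benchmark for rate adaptivity. We show that this benchmark can be off by a polynomial factor, even for a mixture of two centered Gaussians, and we find the correct one. For a noise law $P$, let $r_P(t)$ minimize $h(P*N(0,r^2))-t\log r$, where $h$ is differential entropy. We prove that the minimax error lies between constant multiples of $r_P((1-\eps)d/n)$ and $r_P((1+\eps)d/n)$, with constants that depend only on $\eps$. We assume no symmetry, unimodality, smoothness or moments. We need only that $d$ exceed an iterated logarithm of the other parameters. Since the bounds are sharp in $n$, they locate the sample sizes at which the minimax error jumps. A single estimator, based on a universal code for the residuals, attains the same rate and the same thresholds without knowing $P$, provided that $P$ consists of at most $d/\mathrm{polylog}(n)$ local pieces. This covers every sub-exponential noise law whose oracle error exceeds $\mathrm{polylog}(n)/d$. With $d\log d$ pieces, adaptation is impossible in general.
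\end{abstract}

\section{Introduction}
\label{sec:intro}

Suppose that $Y_i=X_i^\top\beta+Z_i$ for $i=1,\dots,n$, with $X_i\sim N(0,I_d)$ and independent noise $Z_i\sim P$, and write $\tau=d/n$. The best possible error in estimating $\beta$ is of order $\sqrt\tau$ for Gaussian noise and of order $\tau$ for uniform noise. Now take
\begin{equation}
P=(1-\theta\tau)\,N(0,1)+\theta\tau\,N(0,\sigma^2),
\label{eq:twoscale}
\end{equation}
so that about $\theta d$ of the responses are unusually precise. If $\sigma=\tau$, a shift by $\sigma$ moves $P$ by a squared Hellinger distance of order $\theta\tau$. For a large constant $\theta$, the standard reasoning then predicts an error of order $\tau$. This prediction is wrong: as $\tau\to0$, no estimator improves on the order $\sqrt\tau$, whatever the value of $\theta$. If instead $\sigma=\tau^2$, the optimal error falls from $\sqrt\tau$ to $\tau^2$ exactly when $\theta$ crosses $3/2$ (Proposition~\ref{prop:twoscale}). What, then, is the optimal rate for a general noise law, and can it be attained when that law is unknown?

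The second question was raised for the location model by \citet{kao2023}. They attained the rate $n^{-1/\alpha}$, up to logarithms, for symmetric densities that behave like $(1-|z|)^{\alpha-1}$ at the ends of their support. They left open the regression problem, irregularities inside the support, and the need for logarithmic factors. Their benchmark, which later work shares, is the Hellinger modulus
\[
\omega_P(t):=\sup\{\Delta\ge0: H^2(P,P+\Delta)\le t\},
\]
where $P+\Delta$ is the law of $Z+\Delta$. For regression, the strongest results we know of are due to \citet{compton2026}. They prove a lower bound of order $\omega_P(cd/n)$ for symmetric unimodal noise, and an adaptive upper bound of order $\omega_P(kd\,\mathrm{polylog}(n)/n)$ for mixtures of $k$ symmetric log-concave densities. Beyond such shape constraints, even the rate of an oracle who knows $P$ has not been characterized in finite samples.

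We give such a characterization. Let $P_r=P*N(0,r^2)$. Up to a constant factor in the error and a factor $1\pm\eps$ in the sample size, the minimax error is
\begin{equation}
\operatorname*{arg\,min}_{r}\ \bigl\{\,n\,h(P_r)+d\log(1/r)\,\bigr\}.
\label{eq:formula}
\end{equation}
The formula has a simple reading. Specifying a coefficient vector to accuracy $r$ takes $d\log(1/r)$ nats. The residuals of that vector have law $P_r$, and describing them takes $nh(P_r)$ nats. The optimal error is the accuracy that gives the shortest description of the responses. The function in \eqref{eq:formula} can have many local minima, and the minimax error jumps when two of them exchange order.

The same reading suggests how to adapt: describe the residuals with a universal code. We show that this costs nothing, not even in the position of the jumps, as long as the redundancy of the code is at most $d$. We construct one code that works for every law made of $d/\mathrm{polylog}(n)$ local pieces, and show that this number cannot be improved beyond logarithms.

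Section~\ref{sec:method} defines the estimators and gives their basic guarantee. Section~\ref{sec:theory} contains the minimax theorem, the adaptation theorem and examples. Section~\ref{sec:discussion} lists what remains open. The proofs are in the supplementary material.

\subsection{Literature review}

For smooth noise and fixed $d$, adaptation goes back to \citet{stone1975} and \citet{bickel1982}; see \citet{feng2024} for a recent treatment by convex $M$-estimation. Hellinger rates for irregular models come from \citet{lecam1973}, \citet{ibragimov1981} and \citet{birge1983}. In the location model, \citet{compton2025} nearly attain the modulus for mixtures of symmetric log-concave densities, and \citet{wang2026} remove the logarithms for a class containing all symmetric log-concave densities. \citet{compton2025} also show that the modulus can be unattainable for a known symmetric density. The upper bounds of \citet{compton2026} hold for sub-Gaussian designs, which are more general than ours.

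The function in \eqref{eq:formula} has a precedent. It is the limit, for a diffuse prior, of the replica-symmetric potential of the Bayesian linear model. The replica formula was proved by \citet{reeves2019b} for Gaussian noise and by \citet{barbier2019} for general channels. Its stationarity condition appears in the work of \citet{bean2013} on optimal $M$-estimation with log-concave errors. Those results fix the noise law and let $n/d$ tend to a constant, and in that regime they give exact constants. Our bounds do not give the constant in the error. They hold in finite samples, for every ratio $n/d$, and uniformly over $P$. Uniformity matters here, because faster-than-root-$n$ rates come from features of $P$ at scales that shrink with $d/n$. Jumps in the optimal error were studied for sparse regression by \citet{reeves2019a}, and the link between exact recovery and information dimension is due to \citet{wu2010}.

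Our estimators follow the minimum description length principle \citep{barron1991}, and are related to minimum entropy regression \citep{wolsztynski2005}. The proofs split a posterior into shells around the truth, as in \citet{franz1995}. They also use the rotation argument of Maurey and Pisier \citep{pisier1986}, time reversal of the heat flow \citep{follmer1985}, and moment bounds for smoothed scores of the kind given by \citet{gupta2022}.

\subsection{Notation}

We write $\|\cdot\|$ for the Euclidean norm, $G$ for an independent $N(0,1)$ variable and $\phi$ for its density. For densities, $H^2(p,q)=\int(\sqrt p-\sqrt q)^2$, $\TV(p,q)=\frac12\int|p-q|$, and $I(p)=\int (p')^2/p$. The $n$-fold products of $P$ and $p$ are $P^n$ and $p^n$. The constant $C_0$ is universal, while $C$ and $c$ may depend on the parameters named in each statement. All three may change from line to line.

\section{Method}
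\label{sec:method}

We observe independent pairs $(X_i,Y_i)$ with
\[
Y_i=X_i^\top\beta+Z_i,\qquad X_i\sim N(0,I_d),\qquad Z_i\sim P,\qquad \|\beta\|\le R,
\]
where $Z_i$ is independent of $X_i$. In matrix form, $Y=X\beta+Z$. An intercept is absorbed into $P$. A design $N(0,\Sigma)$ with known $\Sigma$ reduces to this case, with the error measured in prediction norm.

\subsection{A class of estimators}

Let $F$ be a bounded, positive probability density on $\R^n$. We think of $-\log F(v)$ as the length of a code for the residual vector $v$. Define $\hat\beta_F$ to be one draw from the density
\begin{equation}
b\mapsto \frac{F(Y-Xb)}{\int_{\|b'\|\le 2R}F(Y-Xb')\,db'},\qquad \|b\|\le 2R.
\label{eq:posterior}
\end{equation}
If $F$ is a product of copies of the noise density, this is the posterior under a flat prior. We will take $F$ to be a mixture of many product densities.

\subsection{The entropy potential}

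For any law $P$ and $r>0$, the law $P_r$ of $Z+rG$ has a smooth positive density $p_r$. Put
\[
\psi_r(w):=-r\,\frac{p_r'(w)}{p_r(w)}=\E[G\mid Z+rG=w],\qquad J(r):=\E\,\psi_r(Z+rG)^2=r^2I(p_r)\le1,
\]
and, for $0\le r\le s$,
\[
\cE(r,s):=\int_r^s J(x)\,\frac{dx}{x}.
\]
If $P$ has finite variance and $r>0$, de Bruijn's identity \citep{stam1959} gives $\cE(r,s)=h(P_s)-h(P_r)$. We use the integral as the definition because it needs no moments. For $t>0$ define the potential
\[
\Phi_t(r):=t\log(R/r)-\cE(r,R),\qquad 0<r\le R,
\]
which is $h(P_r)-t\log r$ up to an additive constant. For $r_0\in(0,R]$, let $r_P(t;r_0)$ be the smallest minimizer of $\Phi_t$ on $[r_0,R]$. If $\cE(0,R)<\infty$, then $\Phi_t(r)\to\infty$ as $r\to0$, and we let $r_P(t)$ be the smallest minimizer on $(0,R]$.

We use three elementary facts. Fisher information decreases under convolution, so $J(x)\ge(x/r)^2J(r)$ for $x\le r$. Integrating gives
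\begin{equation}
J(r)\le3\,\cE(r/e,r).
\label{eq:JE}
\end{equation}
Minimality of $r=r_P(t;r_0)$ gives
\begin{equation}
\cE(r,s)\ge t\log(s/r)\qquad\text{for all }s\in[r,R].
\label{eq:above}
\end{equation}
Minimality of $s=r_P(t)$ gives
\begin{equation}
\cE(x,s)\le t\log(s/x)\quad\text{for all }x\in(0,s],\qquad\text{and}\qquad \log(R/s)\le\cE(0,R)/t.
\label{eq:below}
\end{equation}

\subsection{Proposed procedure}

When $P$ is unknown, we use a code that averages over finite Gaussian mixtures. Its only input besides the data is the bound $R$.

\begin{algorithm}[h]
\caption{Regression with a universal residual code}
\label{alg:main}
\begin{enumerate}
\item For $m,\ell\ge1$, let $\mathcal Q_{m,\ell}$ be the set of densities of mixtures $\sum_{j=1}^m w_jN(\mu_j,v_j^2)$ with $v_j>0$, in which all $w_j,\mu_j,v_j$ are multiples of $2^{-\ell}$ of absolute value at most $2^\ell$.
\item Set
\[
F^\star:=\frac1{n^2}\sum_{m=1}^n\sum_{\ell=1}^n\frac1{|\mathcal Q_{m,\ell}|}\sum_{q\in\mathcal Q_{m,\ell}}q^n .
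\]
\item Output $\hat\beta:=\hat\beta_{F^\star}$, drawn from \eqref{eq:posterior}.
\end{enumerate}
\end{algorithm}

\subsection{Basic properties of the estimators}

All our upper bounds follow from the next theorem. It asks only that $F$ describe noise smoothed at the target scale with an excess length of at most $D$.

\begin{theorem}
\label{thm:basic}
For each $\eps\in(0,1)$ there are constants $K,C,c>0$ with the following property. Let $P$ be any distribution on $\R$, let $D\ge(1+\eps)d$ and $r_0\in(0,R]$, and put $r=r_P(D/n;r_0)$. Suppose that $D\ge C\log\log(16+\log(R/r))$ and that
\begin{equation}
P_\varrho^n\bigl\{F<e^{-D}p_\varrho^n\bigr\}\le\eta\qquad\text{for all }\varrho\in[r/K,r].
\label{eq:code}
\end{equation}
Then, for all $\|\beta\|\le R$,
\[
\Prob\bigl(\|\hat\beta_F-\beta\|>Cr\bigr)\le e^{-cD}+2\eta .
\]
\end{theorem}

We prove Theorem~\ref{thm:basic} in Section~\ref{sec:proof_basic}.

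\begin{remark}
Condition \eqref{eq:code} holds if $\mathrm{KL}(P_\varrho^n\,\|\,F)\le\eta D-1$ for these $\varrho$. This follows from Markov's inequality, because the negative part of $\log(p_\varrho^n/F)$ has mean at most $1$. Any redundancy bound for a class of densities, such as those of \citet{yang1999}, can therefore be used.
\end{remark}

\section{Minimax and adaptive rates of convergence}
\label{sec:theory}

Our main result identifies the rate of an oracle who knows $P$.

\begin{theorem}
\label{thm:minimax}
For each $\eps\in(0,1)$ there are constants $C,c>0$ with the following property. Let $P$ be any distribution with a density and with $\cE(0,R)<\infty$, and suppose that
\begin{equation}
d\ge C\log\log\Bigl(16+\frac nd\,\cE(0,R)\Bigr).
\label{eq:dim}
\end{equation}
\begin{enumerate}
\item There is an estimator $\tilde\beta$, depending on $P$, such that
\[
\sup_{\|\beta\|\le R}\Prob\Bigl\{\|\tilde\beta-\beta\|>C\,r_P\Bigl((1+\eps)\frac dn\Bigr)\Bigr\}\le e^{-cd}.
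\]
\item Every estimator $\tilde\beta$, possibly randomized and depending on $P$, satisfies
\[
\sup_{\|\beta\|\le R}\Prob\Bigl\{\|\tilde\beta-\beta\|>c\,r_P\Bigl((1-\eps)\frac dn\Bigr)\Bigr\}\ge1-e^{-cd}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The assumptions exclude very little. If $P$ has a bounded density $p$ and finite variance, then
\[
\cE(0,R)\le\log\|p\|_\infty+\tfrac12\log\{2\pi e(\mathrm{Var}\,Z+R^2)\}.
\]
If $P=P'*N(0,\sigma^2)$ for a completely arbitrary law $P'$, then $J(x)\le x^2/(x^2+\sigma^2)$, so $\cE(0,R)\le\frac12\log(1+R^2/\sigma^2)$. Thus \eqref{eq:dim} allows atoms and singular components blurred at a scale $\sigma/R$ that is triply exponentially small in $d$. The upper bound in Theorem~\ref{thm:basic} needs no blur, and applies to every $d\ge1$ by enlarging $D$.
\end{remark}

We turn to unknown noise. Fix $A\ge1$. A \emph{local piece at resolution $r_0$} is a law $\nu*N(0,v^2)$, where $0\le v\le n^A$ and $\nu$ is any law supported on a subinterval of $[-n^A,n^A]$ of length at most $r_0+v$. Let $\mathcal P(N,r_0)$ be the class of laws within total variation distance $n^{-3}$ of a mixture of $N$ such pieces.

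\begin{theorem}
\label{thm:adaptive}
For each $\eps\in(0,1)$ and $A\ge1$ there is a constant $C$ with the following property. Let $n\ge2$, $n^{-A}\le r_0\le R\le n^A$ and $d\ge CN\log^2n$. Then the estimator of Algorithm~\ref{alg:main} satisfies, for all $P\in\mathcal P(N,r_0)$ and all $\|\beta\|\le R$,
\[
\Prob\Bigl\{\|\hat\beta-\beta\|>C\,r_P\Bigl((1+\eps)\frac dn;\,r_0\Bigr)\Bigr\}\le\frac1n .
\]
\end{theorem}

The estimator depends on none of $\eps$, $A$, $N$ and $r_0$. If $r_P(t)\ge r_0$, then $r_P(t;r_0)=r_P(t)$. In that case, and under \eqref{eq:dim}, the two theorems show that $\hat\beta$ is as accurate, up to a constant factor, as any oracle that knows $P$ and has $\frac{1-\eps}{1+\eps}\,n$ observations.

The proofs are in Section~\ref{sec:proofs_main}, and we outline them here. Add a Brownian motion to each $Z_i$, and let $L(r)$ be the log-likelihood under $p_r^n$ of the noise blurred to scale $r$. A candidate at distance $r$ from $\beta$ has residuals with law $P_r^n$. No code can describe them much more briefly than $p_r^n$ does, and a rotation argument shows that their log-likelihood is close to $L(r)$ simultaneously in all directions. Hence the shell at distance $r$ has weight at most about $r^de^{L(r)}$ in \eqref{eq:posterior}, for every $F$. A good code attains this weight at the target scale. Finally, time reversal shows that $L(r)-L(s)$ is close to $n\cE(r,s)$. The log-weights of the shells are thus governed by $-n\Phi_{d/n}$. Comparing the minimizing shell with larger shells gives the upper bound. Comparing it with smaller shells, for the true posterior, gives the lower bound.

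\subsection{On the class in Theorem~\ref{thm:adaptive}}

\begin{example}
\label{ex:classes}
Two cases show the scope of $\mathcal P(N,r_0)$.
\begin{enumerate}
\item Suppose only that $\Prob(|Z|>x)\le2e^{-x}$ for all $x>0$. Cutting $[-4\log n,4\log n]$ into intervals shows that $P\in\mathcal P(\lceil8\log n/r_0\rceil,r_0)$ for $n\ge9$. So, if $1\le R\le n^A$ and $C\log^3n\le d\le n$, we may take $r_0=C\log^3n/d$. Adaptation is free for every such law whose oracle error is at least $C\log^3n/d$, however irregular the law is.
\item A mixture of $N$ Gaussians and point masses, with arbitrary weights and with means and standard deviations bounded by $n^A$, belongs to $\mathcal P(N,n^{-A})$. Adaptation is free down to the error $n^{-A}$ once $d\ge CN\log^2n$.
\end{enumerate}
\end{example}

Both the number of pieces and the resolution in the first example are optimal up to logarithmic factors.

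\begin{proposition}
\label{prop:impossible}
Let $n=3d$, $R=1$ and $N=\lceil d\log d\rceil$, with $d$ larger than a universal constant. There is a finite family of densities on $[-1/2,1/2]$, all in $\mathcal P(N,N^{-2})$, such that the following hold with universal $C,c>0$.
\begin{enumerate}
\item For each $P$ in the family, an estimator that knows $P$ has error at most $C/(d\log d)$ with probability at least $1-e^{-cd}$, for every $\beta$.
\item Every estimator that does not know $P$ has error at least $c$ with probability at least $1/2$, for some $P$ in the family and some $\beta$.
\end{enumerate}
\end{proposition}

\subsection{Comparison with the Hellinger modulus}

In this subsection $R=1$. We say that the minimax error is of order $\rho$ if both parts of Theorem~\ref{thm:minimax} hold at constant multiples of $\rho$. The computations are in Section~\ref{sec:proofs_examples}. When $J$ behaves like a power, the formula returns the familiar rates, without logarithmic factors.

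\begin{example}
\label{ex:power}
If $J(r)\asymp r^\alpha$ on $(0,1]$, then $r_P(t)\asymp t^{1/\alpha}$ for small $t$. Under \eqref{eq:dim} the minimax error is then of order $(d/n)^{1/\alpha}$. This applies to the densities $p(z)\propto(1-|z|)_+^{\alpha-1}$, $0<\alpha<2$, of \citet{kao2023}. It also applies, with $\alpha=1$, to every density of bounded variation that has a jump, whether at the boundary of the support or inside it.
\end{example}

When the potential has competing minima, the two benchmarks separate.

\begin{proposition}
\label{prop:twoscale}
Fix $\theta>0$ and $b\ge1$. Let $n\to\infty$ with $\tau=d/n\to0$ and $d\ge\log^3n$, and let $P$ be the mixture \eqref{eq:twoscale} with $\sigma=\tau^b$. Put $\theta_*=(2b-1)/(2b-2)$, with $\theta_*=\infty$ if $b=1$.
\begin{enumerate}
\item The minimax error is of order $\sqrt\tau$ if $\theta<\theta_*$, and of order $\tau^b$ if $\theta>\theta_*$. Algorithm~\ref{alg:main} attains both orders.
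\item If $b=1$ and $\theta\ge4$, then $\omega_P(\theta\tau/200)\le\tau$.
\end{enumerate}
\end{proposition}

So there is no constant $C$ for which $C\omega_P(Cd/n)$ bounds the minimax error, even over mixtures of two centered Gaussians. In particular, the logarithmic factors in the upper bound of \citet{compton2026} for mixtures cannot all be removed.

\begin{example}
\label{ex:cantor}
Let $P$ be the middle-thirds Cantor distribution convolved with $N(0,\sigma^2)$, where $\sigma\le1$. Let $\gamma=\log2/\log3$, and let $n/d$ be a fixed constant. Under \eqref{eq:dim}, the minimax error is of order $1$ if $n/d<1/(1-\gamma)\approx2.71$, and of order $\sigma$ if $n/d>1/(1-\gamma)$. The constants do not depend on $\sigma$.
\end{example}

\section{Discussion}
\label{sec:discussion}

We have characterized the minimax error of Gaussian-design regression by the entropy of the smoothed noise, and shown how much structure in an unknown noise law can be learned for free. Several questions remain.

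\begin{itemize}
\item Our estimators are not computationally efficient. \citet{compton2026} conjecture, with support from a statistical query lower bound, that the optimal error cannot always be attained in polynomial time for mixtures like \eqref{eq:twoscale}.
\item The constants in the error deteriorate as $\eps\to0$. The replica formula suggests that, away from its jumps, $r_P(d/n)$ is the minimax error to first order as $d\to\infty$. We have not proved this.
\item Theorem~\ref{thm:adaptive} is a result for moderate or large $d$, since it pays for learning the whole noise law. For fixed $d$, the shape-constrained results cited above do better on their classes. The best adaptive rate for laws with many more than $d$ pieces is not determined here.
\item We use rotation invariance of the design throughout. For discrete designs, and for the location model, the arithmetic structure of $P$ can matter and a different formula may be needed.
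\end{itemize}

\begin{thebibliography}{99}\small

\bibitem[Barbier et al.(2019)]{barbier2019} Barbier, J., Krzakala, F., Macris, N., Miolane, L. and Zdeborov\'a, L. (2019). Optimal errors and phase transitions in high-dimensional generalized linear models. \emph{Proc. Natl. Acad. Sci.} 116, 5451--5460.

\bibitem[Barron and Cover(1991)]{barron1991} Barron, A. R. and Cover, T. M. (1991). Minimum complexity density estimation. \emph{IEEE Trans. Inform. Theory} 37, 1034--1054.

\bibitem[Bean et al.(2013)]{bean2013} Bean, D., Bickel, P. J., El Karoui, N. and Yu, B. (2013). Optimal M-estimation in high-dimensional regression. \emph{Proc. Natl. Acad. Sci.} 110, 14563--14568.

\bibitem[Bickel(1982)]{bickel1982} Bickel, P. J. (1982). On adaptive estimation. \emph{Ann. Statist.} 10, 647--671.

\bibitem[Birg\'e(1983)]{birge1983} Birg\'e, L. (1983). Approximation dans les espaces m\'etriques et th\'eorie de l'estimation. \emph{Z. Wahrsch. Verw. Gebiete} 65, 181--237.

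\bibitem[Boucheron et al.(2013)]{boucheron2013} Boucheron, S., Lugosi, G. and Massart, P. (2013). \emph{Concentration Inequalities}. Oxford University Press.

\bibitem[Compton and Schramm(2026)]{compton2026} Compton, S. and Schramm, T. (2026). Algorithms for adaptive and heteroskedastic linear regression at the computational threshold. arXiv:2608.18402.

\bibitem[Compton and Valiant(2025)]{compton2025} Compton, S. and Valiant, G. (2025). Attainability of two-point testing rates for finite-sample location estimation. arXiv:2502.05730.

\bibitem[Feng et al.(2024)]{feng2024} Feng, O. Y., Kao, Y.-C., Xu, M. and Samworth, R. J. (2024). Optimal convex $M$-estimation via score matching. arXiv:2403.16688.

\bibitem[F\"ollmer(1985)]{follmer1985} F\"ollmer, H. (1985). An entropy approach to the time reversal of diffusion processes. In \emph{Stochastic Differential Systems: Filtering and Control}, 156--163. Springer.

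\bibitem[Franz and Parisi(1995)]{franz1995} Franz, S. and Parisi, G. (1995). Recipes for metastable states in spin glasses. \emph{J. Physique I} 5, 1401--1415.

\bibitem[Ghosal and van der Vaart(2001)]{ghosal2001} Ghosal, S. and van der Vaart, A. W. (2001). Entropies and rates of convergence for maximum likelihood and Bayes estimation for mixtures of normal densities. \emph{Ann. Statist.} 29, 1233--1263.

\bibitem[Gupta et al.(2022)]{gupta2022} Gupta, S., Lee, J. C. H., Price, E. and Valiant, P. (2022). Finite-sample maximum likelihood estimation of location. \emph{Advances in Neural Information Processing Systems} 35.

\bibitem[Ibragimov and Has'minskii(1981)]{ibragimov1981} Ibragimov, I. A. and Has'minskii, R. Z. (1981). \emph{Statistical Estimation: Asymptotic Theory}. Springer.

\bibitem[Kao et al.(2023)]{kao2023} Kao, Y.-C., Xu, M. and Zhang, C.-H. (2023). Choosing the $p$ in $L_p$ loss: rate adaptivity on the symmetric location problem. arXiv:2303.01992.

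\bibitem[Le Cam(1973)]{lecam1973} Le Cam, L. (1973). Convergence of estimates under dimensionality restrictions. \emph{Ann. Statist.} 1, 38--53.

\bibitem[Pisier(1986)]{pisier1986} Pisier, G. (1986). Probabilistic methods in the geometry of Banach spaces. In \emph{Probability and Analysis}, Lecture Notes in Math. 1206, 167--241. Springer.

\bibitem[Reeves and Pfister(2019)]{reeves2019b} Reeves, G. and Pfister, H. D. (2019). The replica-symmetric prediction for random linear estimation with Gaussian matrices is exact. \emph{IEEE Trans. Inform. Theory} 65, 2252--2283.

\bibitem[Reeves et al.(2019)]{reeves2019a} Reeves, G., Xu, J. and Zadik, I. (2019). The all-or-nothing phenomenon in sparse linear regression. \emph{Conference on Learning Theory}.

\bibitem[Stam(1959)]{stam1959} Stam, A. J. (1959). Some inequalities satisfied by the quantities of information of Fisher and Shannon. \emph{Information and Control} 2, 101--112.

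\bibitem[Stone(1975)]{stone1975} Stone, C. J. (1975). Adaptive maximum likelihood estimators of a location parameter. \emph{Ann. Statist.} 3, 267--284.

\bibitem[Wang and Gao(2026)]{wang2026} Wang, Q. and Gao, C. (2026). Instance-optimal adaptive location estimation via multiscale mid-summaries. arXiv:2609.20749.

\bibitem[Wolsztynski et al.(2005)]{wolsztynski2005} Wolsztynski, E., Thierry, E. and Pronzato, L. (2005). Minimum-entropy estimation in semi-parametric models. \emph{Signal Processing} 85, 937--949.

\bibitem[Wu and Verd\'u(2010)]{wu2010} Wu, Y. and Verd\'u, S. (2010). R\'enyi information dimension: fundamental limits of almost lossless analog compression. \emph{IEEE Trans. Inform. Theory} 56, 3721--3748.

\bibitem[Yang and Barron(1999)]{yang1999} Yang, Y. and Barron, A. (1999). Information-theoretic determination of minimax rates of convergence. \emph{Ann. Statist.} 27, 1564--1599.

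\end{thebibliography}

\clearpage
\setcounter{section}{0}
\setcounter{equation}{0}
\renewcommand{\thesection}{S\arabic{section}}
\renewcommand{\theequation}{S\arabic{equation}}
\renewcommand{\theHsection}{S\arabic{section}}
\renewcommand{\theHequation}{S\arabic{equation}}

\begin{center}
{\Large Supplementary material}
\end{center}

\section{Supplementary material for Section~\ref{sec:method}}

For a candidate $b$ we write $\delta=\beta-b$, so that its residual vector is $Y-Xb=Z+X\delta$. Let $B_1,\dots,B_n$ be standard Brownian motions, independent of each other and of everything else. They are used only in the analysis. Define
\[
W_i(r):=Z_i+B_i(r^2),\qquad L(r):=\sum_{i=1}^n\log p_r(W_i(r)).
\]
We use the following identity twice. If $V\in\R^n$ has a positive density $f$, $U$ is independent of $V$, and $g$ is any probability density, then
\begin{equation}
\E\,\frac{g(V+U)}{f(V)}=\E\int g(v+U)\,dv=1.
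\label{eq:LR}
\end{equation}

\subsection{Supporting lemmas}

\begin{lemma}
\label{lem:score}
Let $\psi=\psi_r(Z+rG)$. Then $\E\psi^{2m}\le(2m-1)!!\,J(r)\le2^{m-1}m!\,J(r)$ for $m\ge1$. Consequently $\E e^{u\psi^2}\le1+2uJ(r)$ for $0\le u\le1/4$.
\end{lemma}

\begin{proof}
Differentiating the conditional mean gives $r\psi_r'(w)=1-\mathrm{Var}(G\mid Z+rG=w)\le1$. Both $\psi$ and $\psi_r'(Z+rG)$ have all moments, since $G$ does. For $m\ge2$, the tower property and Gaussian integration by parts given $Z$ yield
\[
\E\psi^{2m}=\E[\psi^{2m-1}G]=(2m-1)\,\E[\psi^{2m-2}\,r\psi_r'(Z+rG)]\le(2m-1)\,\E\psi^{2m-2}.
\]
Induction gives the moment bound. Summing the exponential series gives $\E e^{u\psi^2}\le1+uJ(r)/(1-2u)$.
\end{proof}

For $a>0$, the vectors $\Gamma_i:=(X_i,B_i(a^2)/a)$ are standard Gaussian in $\R^{d+1}$ and independent of $Z$. For a unit vector $\theta\in\R^{d+1}$ put
\[
\ell_a(\theta):=\sum_{i=1}^n\log p_a(Z_i+a\,\Gamma_i^\top\theta).
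\]
At the last coordinate vector, $\ell_a$ equals $L(a)$.

\begin{lemma}
\label{lem:sphere}
There is a universal constant $C_1$ such that, for all $a,y>0$, with probability at least $1-e^{-y}$,
\[
\sup_{\|\theta\|=1}|\ell_a(\theta)-L(a)|\le\Xi(a,y):=C_1\Bigl\{\sqrt{nJ(a)(d+y)}+d+y\Bigr\}.
\]
\end{lemma}

\begin{proof}
Join two unit vectors $\theta,\theta'$ by a geodesic $(\theta_u)_{0\le u\le\omega}$ of unit speed. Then
\[
\frac{d}{du}\ell_a(\theta_u)=-\sum_{i=1}^n\psi_a(Z_i+a\Gamma_i^\top\theta_u)\;\Gamma_i^\top\dot\theta_u .
\]
Because $\dot\theta_u\perp\theta_u$, the factor $\Gamma_i^\top\dot\theta_u$ is standard normal and independent of the first factor. Jensen's inequality in $u$ and Lemma~\ref{lem:score} give, for $|\lambda|\le1/2$,
\[
\E\exp\Bigl\{\frac\lambda\omega\bigl(\ell_a(\theta')-\ell_a(\theta)\bigr)\Bigr\}\le\Bigl(\E\, e^{\lambda^2\psi_a(Z_1+aG)^2/2}\Bigr)^n\le e^{nJ(a)\lambda^2}.
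\]
Take $|\lambda|=\min\{\sqrt{z/(nJ(a))},1/2\}$. For each $z>0$, with probability at least $1-2e^{-z}$,
\begin{equation}
|\ell_a(\theta')-\ell_a(\theta)|\le\omega\bigl\{2\sqrt{nJ(a)z}+4z\bigr\}.
\label{eq:increment}
\end{equation}

Let $\mathcal N_0$ consist of the last coordinate vector. For $j\ge1$, let $\mathcal N_j$ be a geodesic $\pi2^{-j}$-net of the sphere with at most $4^{j(d+1)}$ points. Link each point of $\mathcal N_j$ to a nearest point of $\mathcal N_{j-1}$, which is within distance $\pi2^{1-j}$. Apply \eqref{eq:increment} to these links with $z=y+3j(d+1)$. The total failure probability is at most $2e^{-y}\sum_{j\ge1}(4/e^3)^{j(d+1)}\le e^{-y}$. Summing along links gives the claimed bound on $\bigcup_j\mathcal N_j$, and continuity extends it to the sphere.
\end{proof}

The next lemma bounds the weight that any code can give to candidates at distance at least $a$.

\begin{lemma}
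\label{lem:far}
Let $F$ be any probability density on $\R^n$, and let $\mu$ be a finite measure on $\{\delta\in\R^d:\|\delta\|\ge a\}$. For $y>0$, with probability at least $1-2e^{-y}$,
\[
\log\int F(Z+X\delta)\,\mu(d\delta)\le\log\mu(\R^d)+L(a)+\Xi(a,y)+y .
\]
\end{lemma}

\begin{proof}
For $\|\delta\|=s\ge a$, define the unit vector $\theta(\delta)=(a\delta/s^2,\sqrt{1-a^2/s^2})$ and set $T_i=a\Gamma_i^\top\theta(\delta)$. Then $\mathrm{Var}(T_i)=a^2=\mathrm{Cov}(T_i,X_i^\top\delta)$. Hence $U=X\delta-T$ is independent of $V=Z+T$. The vector $V$ has density $p_a^n$, and $\log p_a^n(V)=\ell_a(\theta(\delta))$. By \eqref{eq:LR} and Fubini's theorem,
\[
\E\int F(Z+X\delta)\,e^{-\ell_a(\theta(\delta))}\,\mu(d\delta)=\mu(\R^d).
\]
Apply Markov's inequality and Lemma~\ref{lem:sphere}.
\end{proof}

A good code nearly attains this bound. Let $v_d$ be the volume of the unit ball of $\R^d$.

\begin{lemma}
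\label{lem:near}
Suppose that $P_\varrho^n\{F<e^{-D}p_\varrho^n\}\le\eta$ for all $\varrho\in[a/2,a]$. With probability at least $1-2\eta-3e^{-D}$,
\[
\log\int_{\|\delta\|\le a}F(Z+X\delta)\,d\delta\ge\log(v_da^d/4)+L(a)-\Xi(a,D)-2D .
\]
\end{lemma}

\begin{proof}
Fix $\delta$ with $\varrho=\|\delta\|\in[a/2,a]$, and let $\theta=(\delta/a,\sqrt{1-\varrho^2/a^2})$. The vector $V=Z+X\delta$ has density $p_\varrho^n$. The vector $V'=(Z_i+a\Gamma_i^\top\theta)_{i\le n}$ is $V$ plus an independent vector. By \eqref{eq:LR}, $p_\varrho^n(V)\ge e^{-D}p_a^n(V')$ with probability at least $1-e^{-D}$. So the inequality
\[
\log F(Z+X\delta)\ge\ell_a(\theta)-2D
\]
fails with probability at most $\eta+e^{-D}$. By Fubini's theorem and Markov's inequality, with probability at least $1-2\eta-2e^{-D}$ it holds on at least half of the shell $a/2\le\|\delta\|\le a$. That shell has volume at least $v_da^d/2$. Lemma~\ref{lem:sphere} completes the proof.
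\end{proof}

It remains to compare $L$ across scales. For $0\le a<s$ define
\[
S(a,s):=\sum_{i=1}^n\int_a^s\psi_x(W_i(x))^2\,\frac{dx}x .
\]
This quantity has mean $n\cE(a,s)$, and it increases with the interval $[a,s]$.

\begin{lemma}
\label{lem:path}
Let $0<a<s$, $\lambda\in(0,1]$ and $y>0$. Each of the following holds with probability at least $1-2e^{-y}$:
\begin{align}
|L(a)-L(s)-S(a,s)|&\le\lambda S(a,s)+y/\lambda,\label{eq:mart}\\
|S(a,s)-n\cE(a,s)|&\le\lambda n\cE(a,s)+4y\log(s/a)/\lambda.\label{eq:bern}
\end{align}
\end{lemma}

\begin{proof}
Write $f(v,w)=\log p_{\sqrt v}(w)$, and use primes for derivatives in $w$. The heat equation gives $\partial_vf=\frac12\{f''+(f')^2\}$. Consider the reversed path $\widetilde W_u=Z_i+B_i(s^2-u)$ for $0\le u\le s^2-a^2$. Given $Z_i$ it is a Brownian bridge, with drift $(Z_i-\widetilde W_u)/(s^2-u)$. Projecting the drift on the filtration of $\widetilde W$ gives the usual time reversal formula
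\[
d\widetilde W_u=f'(s^2-u,\widetilde W_u)\,du+d\widetilde B_u,
\]
where $\widetilde B$ is a Brownian motion in that filtration. By It\^o's formula,
\[
d f(s^2-u,\widetilde W_u)=\tfrac12(f')^2\,du+f'\,d\widetilde B_u .
\]
Substitute $s^2-u=x^2$ and $(f')^2=\psi_x^2/x^2$, and sum over the independent paths. We obtain $L(a)-L(s)=S(a,s)+M$, where $M$ is the terminal value of a continuous martingale with quadratic variation $2S(a,s)$. Therefore $\E\exp\{\pm\lambda M-\lambda^2S(a,s)\}\le1$, which gives \eqref{eq:mart}.

Next let $\Lambda=\log(s/a)$ and $\mu=\cE(a,s)/\Lambda$. Then $S(a,s)/\Lambda$ is a sum of $n$ independent nonnegative variables with mean $\mu$. By Jensen's inequality and Lemma~\ref{lem:score}, each has $m$th moment at most $2^{m-1}m!\,\mu$. Bernstein's inequality \citep[Theorem 2.10]{boucheron2013}, with variance parameter $4n\mu$ and scale parameter $2$, gives
\[
|S(a,s)-n\cE(a,s)|\le\sqrt{8n\cE(a,s)\Lambda y}+2\Lambda y
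\]
with probability at least $1-2e^{-y}$. This implies \eqref{eq:bern}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:basic}}
\label{sec:proof_basic}

Let $t=D/n$. Let $\lambda\in(0,1/10)$ be a small multiple of $\eps$, chosen at the end, and set $K=2\exp(\lambda^{-2})$ and $j_0=\lceil\lambda^{-3}\rceil$. Put $b_j=re^j$ and $j_1=\lfloor\log(R/r)\rfloor$. We always have $\|\hat\beta_F-\beta\|\le3R$, so we may assume $j_1\ge j_0$. Below, $j$ ranges over $j_0,\dots,j_1$.

\medskip\noindent\textbf{Step 1: a reference scale.}
Direct integration gives
\[
\int_{2r/K}^r\frac{J(x)}{\{\cE(x,r)+t\}^2}\,\frac{dx}x\le\frac1t .
\]
The range has logarithmic length $\lambda^{-2}$. So some $a\in[2r/K,r]$ satisfies
\begin{equation}
\sqrt{nJ(a)D}\le\lambda\{n\cE(a,r)+D\}.
\label{eq:goodscale}
\end{equation}
Write $E_j=n\cE(a,b_j)$. By \eqref{eq:above} we have $E_j\ge Dj$, and in particular $D\le\lambda^2E_j$.

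Let $I_0$ be the denominator of \eqref{eq:posterior}. Its domain contains $\{\|\delta\|\le a\}$. By Lemma~\ref{lem:near} and \eqref{eq:goodscale}, with probability at least $1-2\eta-3e^{-D}$,
\begin{equation}
\log I_0\ge\log(v_da^d)+L(a)-C_0\lambda E_j\qquad\text{for all }j.
\label{eq:den}
\end{equation}

\medskip\noindent\textbf{Step 2: the distant shells.}
Let $I_j$ be the integral of $F(Z+X\delta)$ over $e^2b_j\le\|\delta\|<e^3b_j$. These shells cover all $\delta$ with $e^2b_{j_0}\le\|\delta\|\le3R$. Put $y_j=\lambda^2Dj$. By \eqref{eq:JE} we have $nJ(b_j)\le3E_j$, and also $d+y_j\le2\lambda^2E_j$. Lemma~\ref{lem:far} at scale $b_j$ gives, with probability at least $1-2e^{-y_j}$,
\begin{equation}
\log I_j\le\log\{v_d(e^3b_j)^d\}+L(b_j)+C_0\lambda E_j .
\label{eq:num}
\end{equation}

\medskip\noindent\textbf{Step 3: comparison of scales.}
We claim that, with probability at least $1-e^{-cD}$,
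\begin{equation}
S(a,b_j)\ge(1-3\lambda)E_j\qquad\text{for all }j.
\label{eq:Slower}
\end{equation}
Divide the indices into groups labelled by integers $u,m\ge0$, according to
\[
2^u\le j<2^{u+1},\qquad (1+\lambda)^m\le\frac{E_j}{2^uD}<(1+\lambda)^{m+1}.
\]
Let $j'$ be the smallest index in a nonempty group. Since $\log(b_{j'}/a)\le2j'$, inequality \eqref{eq:bern} with $y=\lambda^2E_{j'}/(8j')$ gives $S(a,b_{j'})\ge(1-2\lambda)E_{j'}$. The failure probability is at most $2\exp\{-\lambda^2D(1+\lambda)^m/16\}$. By monotonicity of $S$, the bound in \eqref{eq:Slower} then holds throughout the group. For $D\ge C$, the failure probabilities sum over $m$ to at most $4e^{-\lambda^2D/16}$. There are at most $1+\log_2j_1$ values of $u$, so the assumption on $D$ proves the claim.

Combine \eqref{eq:Slower} with \eqref{eq:mart}, taking $y=y_j$. Outside a further event of probability at most $\sum_j2e^{-y_j}$,
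\begin{equation}
L(a)-L(b_j)\ge(1-\lambda)(1-3\lambda)E_j-\lambda Dj\ge(1-5\lambda)E_j\qquad\text{for all }j.
\label{eq:gain}
\end{equation}

\medskip\noindent\textbf{Step 4: conclusion.}
We have $\log(e^3b_j/a)\le j+3+\lambda^{-2}\le(1+4\lambda)j$ and $d\le(1-\eps/2)D$. If $\lambda$ is a small enough multiple of $\eps$, then \eqref{eq:den}, \eqref{eq:num} and \eqref{eq:gain} give
\[
\log\frac{I_j}{I_0}\le(1+4\lambda)\,dj-(1-C_0\lambda)E_j\le-\frac{\eps}{4}\,Dj .
\]
So \eqref{eq:posterior} gives mass at most $\sum_{j\ge j_0}e^{-\eps Dj/4}$ to $\{\|b-\beta\|\ge e^{j_0+2}r\}$. Adding this to the failure probabilities above, and using $D\ge C$, proves the theorem. \qed

\section{Supplementary material for Section~\ref{sec:theory}}

\subsection{Proofs of Theorems~\ref{thm:minimax} and~\ref{thm:adaptive}}
\label{sec:proofs_main}

To verify \eqref{eq:code} we use the following fact. If $f$ and $g$ are probability densities, then
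\begin{equation}
\int_{\{g<f/2\}}f\le2\int(f-g)_+=2\,\TV(f,g).
\label{eq:TV}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:minimax}, part 1]
Let $D=(1+\eps)d$ and $r=r_P(D/n)$. We apply Theorem~\ref{thm:basic} with $r_0=r$. Its condition on $D$ follows from \eqref{eq:below} and \eqref{eq:dim}, so only the code remains to be constructed.

Put $r_1=r/K$. By \eqref{eq:JE} and \eqref{eq:below}, $nJ(r_1)\le3D\log(eK)$. For $u\in[0,r]$, let $q_u$ be the density of $P_{r_1}*N(0,u^2)$. These densities include $p_\varrho$ for all $\varrho\in[r/K,r]$. A shift by $\Delta$ moves $p_{r_1}$ by a squared Hellinger distance of at most $\Delta^2I(p_{r_1})/4$. By joint convexity, $H^2(q_u,q_{u'})\le(u-u')^2I(p_{r_1})/4$. Therefore
\[
\TV(q_u^n,q_{u'}^n)\le\sqrt n\,H(q_u,q_{u'})\le C\sqrt D\,|u-u'|/r .
\]
Let $F$ be the average of $q_u^n$ over $\lceil e^{D/2}\rceil$ equally spaced values of $u$ in $[0,r]$. By \eqref{eq:TV}, condition \eqref{eq:code} holds with $\eta=C\sqrt De^{-D/2}$. Take $\tilde\beta=\hat\beta_F$.
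\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minimax}, part 2]
Let $s=r_P((1-\eps)d/n)$, and let $p$ be the density of $P$. Let $\lambda$ be a small multiple of $\eps$, and put $j_0=\lceil\lambda^{-2}\rceil$ and $a_j=se^{-j}$. By \eqref{eq:dim} we may assume $d\ge1/\lambda$. Draw $\beta$ from the uniform law $\Pi$ on the sphere of radius $s\le R$. The posterior is $p^n(Y-Xb)\,\Pi(db)/I_0$, where
\[
I_0=\int p^n(Y-Xb)\,\Pi(db).
\]
We show that it gives little mass to a neighborhood of $\beta$. Lemmas~\ref{lem:sphere} and~\ref{lem:far} are applied conditionally on $\beta$.

\medskip\noindent\textbf{Step 1: the normalizing constant.}
The quantity $I_0$ is the conditional density of $Y$ given $X$, evaluated at $Y$. Hence $I_0\ge e^{-d}p_s^n(Y)$ with probability at least $1-e^{-d}$. Moreover, $\log p_s^n(Y)=\ell_s((\beta/s,0))$, and $nJ(s)\le3d$ by \eqref{eq:JE} and \eqref{eq:below}. By Lemma~\ref{lem:sphere}, with probability at least $1-2e^{-d}$,
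\begin{equation}
\log I_0\ge L(s)-C_0d .
\label{eq:den2}
\end{equation}

\medskip\noindent\textbf{Step 2: the nearby shells.}
For $j\ge j_0$, let $I_j$ be the part of the integral $I_0$ over $a_j\le\|b-\beta\|<ea_j$. A spherical cap $\{b:\|b-\beta\|\le\varrho s\}$ with $\varrho\le1$ has $\Pi$-measure at most $\varrho^{d-1}$. So the $j$th shell has prior mass at most $e^{-(j-1)(d-1)}$.

Put $y_j=\lambda^2dj\ge d$. By \eqref{eq:JE} and \eqref{eq:below}, $nJ(a_j)\le3d(j+1)$, so that $\Xi(a_j,y_j)+y_j\le C_0\lambda dj$. Apply Lemma~\ref{lem:far} with $F=p^n$, and then \eqref{eq:mart}. With probability at least $1-4e^{-y_j}$,
\begin{equation}
\log I_j\le-(j-1)(d-1)+L(s)+(1+\lambda)S(a_j,s)+C_0\lambda dj .
\label{eq:num2}
\end{equation}

\medskip\noindent\textbf{Step 3: a uniform bound on $S$.}
We claim that, with probability at least $1-e^{-cd}$,
\begin{equation}
S(a_j,s)\le(1-\eps+C_0\lambda)\,dj\qquad\text{for all }j\ge j_0.
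\label{eq:Supper}
\end{equation}
Let $j_1=e^dn\cE(0,R)/(\lambda d)$. By Markov's inequality, $S(0,s)\le\lambda dj_1$ with probability at least $1-e^{-d}$. This covers all $j\ge j_1$.

For smaller $j$, consider the values $u=(1+\lambda)^k\le(1+\lambda)j_1$ with integer $k\ge0$. For each of them, \eqref{eq:below} and \eqref{eq:bern} with $y=\lambda^2d$ give
\[
S(se^{-u},s)\le(1-\eps+5\lambda)\,du
\]
with probability at least $1-2e^{-\lambda^2d}$. There are at most $C\{d+\log(16+n\cE(0,R)/d)\}$ such values. By \eqref{eq:dim}, the total failure probability is at most $e^{-cd}$. Each $j<j_1$ has such a $u$ in $[j,(1+\lambda)j]$, and monotonicity of $S$ proves \eqref{eq:Supper}.

\medskip\noindent\textbf{Step 4: conclusion.}
Combine \eqref{eq:den2}, \eqref{eq:num2} and \eqref{eq:Supper}, using $d\le\lambda^2dj$ and $j\le\lambda dj$. If $\lambda$ is a small enough multiple of $\eps$, then
\[
\log\frac{I_j}{I_0}\le-(\eps-C_0\lambda)\,dj\le-\frac{\eps}{2}\,dj\qquad\text{for all }j\ge j_0.
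\]
The point $\beta$ itself has no prior mass. Thus an independent posterior draw $\beta'$ satisfies $\Prob(\|\beta'-\beta\|<ea_{j_0})\le e^{-cd}$.

Let $\tilde\beta$ be any estimator. Given the data and the randomization of $\tilde\beta$, the vectors $\beta$ and $\beta'$ are independent and identically distributed. By Jensen's inequality,
\[
\Prob(\|\tilde\beta-\beta\|\le a_{j_0})^2\le\Prob(\|\beta'-\beta\|\le2a_{j_0})\le e^{-cd}.
\]
The supremum over $\beta$ is at least the average under $\Pi$, and $a_{j_0}=e^{-j_0}s$. This proves part 2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:adaptive}]
Let $D=(1+\eps)d$ and $r=r_P(D/n;r_0)$. If $n<d$, then $\Phi_{D/n}$ is strictly decreasing, so $r=R$ and the claim is trivial. Assume $n\ge d$. The condition on $D$ in Theorem~\ref{thm:basic} holds because $\log(R/r)\le2A\log n$. We verify \eqref{eq:code} by moment matching, as in \citet{ghosal2001}.

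Fix $\varrho\in[r/K,r]$. Convolution with $N(0,\varrho^2)$ turns a local piece into $\nu*N(0,\bar v^2)$, where $\bar v=\sqrt{v^2+\varrho^2}\ge(v+r_0)/(2K)$. So $\nu$ is supported within distance $K\bar v$ of some point $z_0$. By Carath\'eodory's theorem, there is a law $\nu'$ on the same interval that has at most $m$ atoms and the same first $m-1$ moments as $\nu$. Expand the density of $N(z,\bar v^2)$ in $z$ around $z_0$. Since $\int|\phi^{(m)}|\le\sqrt{m!}$, the Taylor remainder of order $m$ has $L_1$ norm at most $K^m/\sqrt{m!}$. Therefore, with $m=\lceil C\log n\rceil$,
\[
\TV\bigl(\nu*N(0,\bar v^2),\,\nu'*N(0,\bar v^2)\bigr)\le K^m/\sqrt{m!}\le n^{-3}.
\]

Doing this for every piece gives a mixture of $Nm$ Gaussians. Its means are bounded by $n^A$, and its standard deviations lie in $[n^{-A}/K,2n^A]$. Rounding all parameters to multiples of $2^{-\ell}$, while keeping the sum of the weights equal to one, changes the mixture by at most $(Nm+2Kn^A)2^{-\ell}$ in total variation. This is at most $n^{-3}$ for $\ell=\lceil C\log n\rceil$. The assumption $n\ge d\ge CN\log^2n$ ensures that $Nm\le n$ and $\ell\le n$.

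We have found $q\in\mathcal Q_{Nm,\ell}$ with $\TV(p_\varrho,q)\le3n^{-3}$, and hence $\TV(p_\varrho^n,q^n)\le3n^{-2}$. Since $|\mathcal Q_{Nm,\ell}|\le e^{9Nm\ell}$,
\[
F^\star\ge n^{-2}e^{-9Nm\ell}q^n\ge2e^{-D}q^n .
\]
By \eqref{eq:TV}, condition \eqref{eq:code} holds with $\eta=6n^{-2}$. Finally, $e^{-cD}+12n^{-2}\le1/n$ when the constant in $n\ge d\ge CN\log^2n$ is large enough.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:impossible}}

Divide $[-1/2,1/2]$ into $N$ blocks of length $1/N$, and each block into $N$ cells of length $N^{-2}$. Choose one cell in each block, and let $P$ be uniform on the union of the chosen cells. The family consists of all such laws. Each lies in $\mathcal P(N,N^{-2})$ and has $\cE(0,1)\le\log N+2$.

For part 1, take $\eps=1/5$, so that $t=(1+\eps)d/n=2/5$. Every block has mass $1/N$. For $r\in[1/N,1]$ this gives $p_r\le2$, and so $h(P_r)-t\log r\ge-\log2$. At $r=N^{-2}$, conditioning on the cell gives $h(P_r)\le-\log N+2$, and so $h(P_r)-t\log r\le-\frac15\log N+2$. For large $d$ it follows that $r_P(t)<1/N$, and Theorem~\ref{thm:minimax} applies.

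For part 2, choose the cells independently and uniformly, and draw $\beta$ uniformly from the unit sphere. Given $Z_1,\dots,Z_{i-1}$, the density of $Z_i$ equals $1$ on the blocks not yet visited. On a visited block it equals $N$ on the chosen cell and $0$ elsewhere. By the chain rule, $h(Z)\ge-n^2(\log N)/N\ge-18d$. Each $Y_i$ has variance $13/12$, so $h(Y\mid X)\le2n$. The mutual information between $\beta$ and $(X,Y)$ is therefore
\[
h(Y\mid X)-h(Z)\le24d .
\]
Any ball of radius $c\le1/2$ has prior mass at most $(2c)^{d-1}$. Fano's inequality gives
\[
\Prob(\|\tilde\beta-\beta\|\le c)\le\frac{24d+\log2}{(d-1)\log(1/(2c))},
\]
which is at most $1/2$ for a small universal $c$. \qed

\subsection{Proofs for the examples}
\label{sec:proofs_examples}

\begin{proof}[Proof of Proposition~\ref{prop:twoscale}]
Write $w=\theta\tau\le1/2$ and $v=\sqrt{\sigma^2+r^2}$. We first show that, uniformly in $r\le1$,
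\begin{equation}
h(P_r)=\tfrac12\log\{2\pi e(1+r^2)\}-w\log(1+w/v)+O(w).
\label{eq:hmix}
\end{equation}
Let $q$ and $g$ be the densities of $N(0,1+r^2)$ and $N(0,v^2)$. Then $h(P_r)=-\int p_r\log q-\mathrm{KL}(p_r\,\|\,q)$, and the first term is $\frac12\log\{2\pi e(1+r^2)\}+O(w)$. Also
\[
\mathrm{KL}(p_r\,\|\,q)=(1-w)\int q\log(1-w+wg/q)+w\int g\log(1-w+wg/q).
\]
The first integral lies in $[\log(1-w),0]$. The second is at most $\log(1+\sqrt2w/v)$, because $g/q\le\sqrt2/v$. By convexity of $x\mapsto\log(1-w+we^x)$ and the bound $\mathrm{KL}(g\,\|\,q)\ge\log(1/v)-1/2$, it is at least $\log\{(1+w/v)/2\}$. This proves \eqref{eq:hmix}.

Let $t=\kappa\tau$ with $\kappa=1\pm\eps$, where $\eps$ is so small that $\theta/\theta_*\notin[1-\eps,1+\eps]$. Up to a common additive constant and an error $O(\tau)$, formula \eqref{eq:hmix} gives
\[
\Phi_t(r)=
\begin{cases}
\frac12\log(1+r^2)+\kappa\tau\log(1/r), & \tau\le r\le1,\\[2pt]
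-\theta\tau\log\{\tau/\max(r,\tau^b)\}+\kappa\tau\log(1/r), & r\le\tau .
\end{cases}
\]
The first expression has minimum $\frac\kappa2\tau\log(1/\tau)+O(\tau)$, and it is within $O(\tau)$ of this value only for $r\asymp\sqrt\tau$. The second is piecewise linear in $\log r$, with minimum
\[
\min\{\kappa,\ \kappa b-\theta(b-1)\}\,\tau\log(1/\tau).
\]
If $\theta<\kappa\theta_*$, the first minimum is the smaller one, and $r_P(t)\asymp\sqrt\tau$. If $\theta>\kappa\theta_*$, the second is smaller. In that case $\theta>\kappa$, so the second expression grows linearly in $|\log(r/\tau^b)|$ on both sides of $\tau^b$, and $r_P(t)\asymp\tau^b$. Part 1 now follows from Theorem~\ref{thm:minimax}, and from Theorem~\ref{thm:adaptive} with $N=2$, $A=b+1$ and $r_0=n^{-A}$.

For part 2 we have $\sigma\le w/4$. The interval $[-\sigma,0]$ has $P$-mass at least $0.341w$. For $\Delta\ge\sigma$, unimodality bounds its mass under $P+\Delta$ by $P([-2\sigma,-\sigma])\le0.136w+0.4\sigma\le0.236w$. Hence $H^2(P,P+\Delta)\ge(\sqrt{0.341}-\sqrt{0.236})^2w>w/200$.
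\end{proof}

\begin{proof}[Proof of Example~\ref{ex:power}]
Let $r=r_P(t)$. By \eqref{eq:JE} and \eqref{eq:below}, $J(r)\le3t$. For small $t$ this forces $er\le1$, and then \eqref{eq:above} gives $\cE(r,er)\ge t$. Thus $r\asymp t^{1/\alpha}$.

To bound $J$ from above, write
\[
J(r)=\iint\psi_r(w)\,g\,\phi(g)\{p(w-rg)-p_r(w)\}\,dg\,dw .
\]
Factor the difference of densities into the difference and the sum of their square roots. The Cauchy--Schwarz inequality and convexity give
\[
J(r)\le4\,\E\bigl[G^2H^2(P+rG,P_r)\bigr]\le4\,\E\bigl[G^2H^2(P+rG,P+rG')\bigr],
\]
where $G'$ is an independent copy of $G$. So $H^2(P,P+\Delta)\le C|\Delta|^\alpha$ implies $J(r)\le Cr^\alpha$. This Hellinger bound holds for $p(z)\propto(1-|z|)_+^{\alpha-1}$ with $0<\alpha<2$ \citep{kao2023}. It holds with $\alpha=1$ for a density of bounded variation, since $H^2$ is at most the $L_1$ distance.

To bound $J$ from below, the Cauchy--Schwarz inequality on an interval $[u_1,u_2]$ gives
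\[
J(r)\ge\frac{r^2\{p_r(u_1)-p_r(u_2)\}^2}{P_r([u_1,u_2])}.
\]
For the first family, use $[1,\infty)$. Both $rp_r(1)$ and $P_r([1,\infty))$ are of order $r^\alpha$. For a jump at $z_0$, use $[z_0-r,z_0+r]$. As $r\to0$, the difference in braces has a nonzero limit, and the denominator is $O(r)$. For $r$ bounded away from zero, use $J(r)\ge r^2J(1)>0$.
\end{proof}

\begin{proof}[Proof of Example~\ref{ex:cantor}]
Let $v=\sqrt{\sigma^2+r^2}$, and choose $k\ge0$ with $3^{-k}\asymp v$. The Cantor distribution gives mass $2^{-k}\asymp v^\gamma$ to each of $2^k$ disjoint intervals of length $3^{-k}$. Hence $p_r\le C_0v^{\gamma-1}$, while conditioning on the interval gives $h(P_r)\le k\log2+\log(C_0v)$. Together these show that $h(P_r)=(1-\gamma)\log v+O(1)$. Up to an additive constant,
\[
\Phi_t(r)=(1-\gamma)\log\max(r,\sigma)-t\log r+O(1).
\]
Its minimizer is of order $1$ if $t>1-\gamma$, and of order $\sigma$ if $0<t<1-\gamma$. Apply Theorem~\ref{thm:minimax} with a small $\eps$.
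\end{proof}

\end{document}
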